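\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Inv}{\mathfrak{M}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\Cess}{C^*_{\mathrm{ess}}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\condlip}{\ensuremath{\mathsf{(BL)}}}
\newcommand{\condmin}{\ensuremath{\mathsf{(Min)}}}

\begin{document}

\title[Comparison for minimal foliations]{Dynamical comparison and pure infiniteness for minimal foliations}
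\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minimal foliation, and every minimal $C^1$ action of a
countable group on a manifold, has dynamical comparison. No amenability or
freeness is assumed. Consequently, a simple foliation C$^*$-algebra is stably
finite if there is a holonomy invariant transverse measure, and purely
infinite if there is none.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The C$^*$-algebra $C^*_r(M;F)$ of a foliation $F$ on a manifold $M$ was
defined by A.~Connes~\cite{Co} as a substitute for the algebra of continuous
functions on the leaf space. T.~Fack and G.~Skandalis~\cite{FS} proved that,
when the holonomy groupoid is Hausdorff, this algebra is simple exactly when
every leaf is dense. A holonomy invariant transverse Radon measure then gives
a faithful trace, and the algebra is stably finite. If there is no such
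measure, the analogy with factors of type III suggests that the algebra is
purely infinite. This does not follow from general theory, since
M.~R{\o}rdam~\cite{Ro} constructed a simple C$^*$-algebra with neither
property.

It is a well-known problem to decide which simple algebras of dynamical origin
obey this dichotomy. Pure infiniteness was obtained from local contractions by
M.~Laca and J.~Spielberg~\cite{LS} and by
C.~Anantharaman-Delaroche~\cite{AD}. The general results
of~\cite{RoS,BL,RS,Ma,KMP} are conditional on a regularity property of the
dynamics, such as the \emph{comparison} property of D.~Kerr~\cite{Ke}.
Comparison says that if a compact set is smaller than an open set for every
invariant measure, then it can be cut into finitely many pieces which move
disjointly into the open set. It was established under growth conditions by
T.~Downarowicz and G.~Zhang~\cite{DZ} and by P.~Naryshkin~\cite{Na}, and for
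amenable actions of many nonamenable groups in~\cite{GGKN}. More recent work
treats amenable groups~\cite{GL}, amenable ample groupoids~\cite{ET,LMW}, and
local homeomorphisms~\cite{GHK}. On the other hand, P.~Boldrini and
A.~Prasad~\cite{BP} showed that a minimal action on the Cantor set can fail
to have comparison. To our knowledge, both comparison and the dichotomy have
remained open for minimal foliations and for minimal smooth actions on closed
manifolds.

We settle both questions in every codimension. Our main result
(Theorem~\ref{thm:comparison}) says that every minimal pseudogroup generated
by countably many bi-Lipschitz maps of a locally compact subset of $\R^q$ has
comparison. It follows that every simple foliation C$^*$-algebra is stably
finite or purely infinite, according as an invariant transverse measure exists
or not (Theorem~\ref{thm:dichotomy} and Corollary~\ref{cor:foliation}). The
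holonomy groupoid need not be amenable or Hausdorff. Comparison can fail if
the Lipschitz condition is weakened to a H\"older condition
(Proposition~\ref{prop:sharp}).

The plan of the paper is as follows. Section~\ref{sec:prelim} fixes the
setting and collects facts on sets with thin boundary. In
Section~\ref{sec:fractional} we turn the inequality of measures into a
fractional solution of the packing problem. We also show, by the Lov\'asz
local lemma, that a fractional solution can be rounded to one of bounded
multiplicity if its load is polynomially small in the number of maps used and
in their Lipschitz constants. In Section~\ref{sec:comparison} we use
augmenting paths to pack everything except a remainder. The load of this
remainder decays exponentially in the length of the paths, while the number of
maps and the Lipschitz constants grow at most exponentially, so the rounding
applies. Section~\ref{sec:dichotomy} contains the consequences for operator
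algebras and the discussion of sharpness.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Pseudogroups and their algebras}

Let $X$ be a nonempty locally compact subset of $\R^q$, $q\ge1$, with the
metric given by the maximum norm. Closures and boundaries are taken in $X$.
Let $\cG$ be a pseudogroup of homeomorphisms between open subsets of $X$. We
consider the following two conditions.
\begin{description}
\item[\condlip] $\cG$ is generated by countably many bi-Lipschitz maps.
\item[\condmin] Every $\cG$-orbit is dense in $X$.
\end{description}
The Lipschitz constants in {\condlip} need not be uniformly bounded. Both
conditions are assumed from now on, except in Section~\ref{sec:sharp}.

Let $\cS$ be the countable set consisting of the identity and of all finite
compositions of the generators and their inverses. Every element of $\cS$ is
bi-Lipschitz, and every element of $\cG$ agrees locally with elements of
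$\cS$. For $s\in\cS$ and $f\in C_c(\dom s)$ we put $s_*f=f\circ s^{-1}$,
extended by zero. A Radon measure $\mu$ on $X$ is \emph{invariant} if
$\mu(s_*f)=\mu(f)$ for all such $s$ and $f$. The set of nonzero invariant
Radon measures, which may be empty, is denoted by $\Inv$.

\begin{example}
Let $F$ be a $C^1$ foliation of codimension $q$ on a second countable
manifold. A complete transversal can be identified with a countable disjoint
union $X$ of open discs in $\R^q$. The holonomy pseudogroup satisfies
{\condlip}, and it satisfies {\condmin} exactly when every leaf is dense.
The elements of $\Inv$ are the holonomy invariant transverse measures. The
restriction of the holonomy to any minimal set also satisfies both conditions.
\end{example}

\begin{example}
A minimal action of a countable group by $C^1$ diffeomorphisms of a second
countable manifold satisfies both conditions, once the manifold is embedded in
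some $\R^q$. So does a minimal action by bi-Lipschitz maps of a compact
doubling metric space $(X,d)$, because $(X,d^{1/2})$ has a bi-Lipschitz
embedding into some $\R^q$ by Assouad's theorem~\cite{As}. In both cases we
take restrictions of group elements as generators.
\end{example}

Let $G$ be the \'etale groupoid of germs of $\cG$, which may be
non-Hausdorff. For $s\in\cS$ and $f\in C_c(\dom s)$, let $u_sf$ be the
function on $G$ which equals $f(x)$ at the germ of $s$ at $x$ and vanishes at
all other germs. These functions span a convolution algebra. It has a regular
representation $\lambda_x$ on $\ell^2(G_x)$ for each $x\in X$, where $G_x$ is
the set of germs with source $x$. Its completion for the norm
$\sup_x\norm{\lambda_x(\cdot)}$ is $C^*_r(G)$. The subalgebra $C_c(X)$
contains an approximate unit of $C^*_r(G)$. For a foliation, $C^*_r(M;F)$ is
stably isomorphic to $C^*_r(G)$~\cite{HS}. The properties of C$^*$-algebras
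considered below are invariant under stable isomorphism.

\subsection{Transports}

\begin{dfn}
A \emph{transport} of $E\subset X$ into $U\subset X$ is a finite family
$(E_i,s_i)_i$ with $s_i\in\cS$ and $E_i\subset\dom s_i$ compact, such that
$E\subset\bigcup_iE_i$ and $s_iE_i\subset U$. Its \emph{multiplicity} is the
maximum of $\sum_i1_{s_iE_i}$. We write $E\prec U$ if there is a transport of
multiplicity at most $1$.
\end{dfn}

If $E\prec U$, $E'\prec U'$ and $U\cap U'=\emptyset$, then
$E\cup E'\prec U\cup U'$. If $E\prec U$ and $U$ is open, we may replace the
$E_i$ by small compact neighborhoods. Hence $E$ is covered by finitely many
open sets $V_i$ such that the $s_iV_i$ are disjoint subsets of $U$, and
$V\prec U$ holds for some open $V\supset E$.

\begin{dfn}
We say that $\cG$ has \emph{comparison} if $K\prec U$ whenever $K$ is compact,
$U$ is open and nonempty, and $\mu(K)<\mu(U)$ for all $\mu\in\Inv$.
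\end{dfn}

For a group action on a compact space, this gives comparison in the sense
of~\cite[Definition~3.2]{Ke}.

\begin{rmk}
\label{rmk:isolated}
If $X$ has an isolated point, then by {\condmin} it is a single discrete
orbit. The counting measure is then invariant, and comparison is obvious.
Until the end of the proof of Theorem~\ref{thm:comparison} we therefore assume
that $X$ has no isolated points.
\end{rmk}

The next lemma shows that bounded multiplicity is enough, provided that the
bound does not depend on the target. Reductions of this kind appear
in~\cite{Na,GGKN}.

\begin{lem}
\label{lem:multiplicity}
Let $W$ be a nonempty open set.
\begin{enumerate}
\item For every $n$ there are a nonempty open set $W_0$ and
$t_1,\dots,t_n\in\cS$ defined on $W_0$ such that $W_0,t_1W_0,\dots,t_nW_0$ are
pairwise disjoint subsets of $W$.
\item For every $m\ge1$ there is a nonempty open set $W_0$ such that
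$E\prec W$ whenever $E$ has a transport into $W_0$ of multiplicity at most
$m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The orbit of a point $x\in W$ meets $W$ in infinitely many points. Choose
distinct points $x,t_1x,\dots,t_nx$ in $W$, and let $W_0$ be a small
neighborhood of $x$.

(2) Apply (1) with $n=m^2$, and index the maps as $t_{k,l}$ with
$1\le k,l\le m$. Let $(E_i,s_i)_{i\in I}$ be a transport into $W_0$ of
multiplicity at most $m$. Order $I$ linearly and put $C_i=s_iE_i$. By
compactness, for small $r>0$ at most $m$ of the functions
\[
\varphi_i=\max\{0,\,1-\dist(\cdot,C_i)/r\}
\]
are nonzero at any point. For $J\subset I$ with $1\le|J|\le m$, consider the
closed set
\[
Y_J=\{y \mid \varphi_i(y)\ge\varphi_j(y)+1/m
\text{ for all } i\in J,\ j\notin J\}.
\]
If $J\ne J'$ and $|J|=|J'|$, then $Y_J\cap Y_{J'}=\emptyset$, as one sees by
taking $i\in J\setminus J'$ and $j\in J'\setminus J$.

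Let $y\in C_i$. List the numbers $\varphi_j(y)$ in decreasing order, followed
by zeros. The first term is $1$ and the $(m+1)$-st is $0$, so for some
$k\le m$ the $k$-th term exceeds the next by at least $1/m$. The set $J$ of
the first $k$ indices contains $i$, and $y\in Y_J$. Thus $C_i$ is the union of
the compact sets $C_i\cap Y_J$ with $J\ni i$.

Move $s_i^{-1}(C_i\cap Y_J)$ by $t_{k,l}s_i$, where $k=|J|$ and $l$ is the
position of $i$ in $J$. The sets $C_i\cap Y_J$ with a given pair $(k,l)$ are
pairwise disjoint, so this transport has multiplicity at most $1$.
\end{proof}

\subsection{Thin boundaries}

We call a compact set \emph{thin} if, for some $N\ge1$, it meets every orbit
in at most $N$ points. The construction of such boundaries by general position
goes back to E.~Lindenstrauss~\cite{Li}; see~\cite{GHK} for thin boundaries in
minimal systems which are not free. In our setting the proofs are short.

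\begin{lem}
\label{lem:thin}
If $E$ is thin, then $E\prec W$ for every nonempty open set $W$.
\end{lem}

\begin{proof}
Take $W_0$ from Lemma~\ref{lem:multiplicity}(2) with $m=2^qN$. The open sets
$s^{-1}W_0$, $s\in\cS$, cover $X$. Hence, for a sufficiently fine grid of
closed cubes $Q$, each nonempty $E\cap Q$ is mapped into $W_0$ by some
$s_Q\in\cS$. If $y\in s_Q(E\cap Q)$, then $Q$ contains one of the at most $N$
points of $E$ in the orbit of $y$. Each point lies in at most $2^q$ cubes, so
the multiplicity is at most $m$.
\end{proof}

Let $\cR$ be the family of relatively compact subsets of $X$ with thin
boundary. It is closed under finite unions, intersections and differences. If
$E\in\cR$, $s\in\cS$ and $\overline E\subset\dom s$, then
$\partial(sE)=s(\partial E)$, and so $sE\in\cR$.

\begin{lem}
\label{lem:basis}
If $K$ is a compact subset of an open set $O$, there is an open set $V\in\cR$
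with $K\subset V\subset\overline V\subset O$.
\end{lem}

\begin{proof}
Fix a countable family of compact sets which contains a neighborhood basis of
every point. Suppose that $C$ belongs to this family, that
$s_0,\dots,s_q\in\cS$ are defined on $C$, and that the sets $s_iC$ are
pairwise disjoint. Consider the set of $f\in C_b(X,\R)$ for which the map
\[
(f\circ s_0,\dots,f\circ s_q)\colon C\to\R^{q+1}
\]
omits $0$. This set is open, and we claim that it is dense. Given $f$,
approximate it on $\bigcup_is_iC$ by a Lipschitz function. The corresponding
map on $C\subset\R^q$ is Lipschitz, so its image is null and omits some
arbitrarily small vector $(c_0,\dots,c_q)$. Subtract $c_i$ on $s_iC$, and
extend the resulting small change of $f$ to $X$ by Tietze's theorem. This
proves the claim.

Let $f_0\in C_b(X,\R)$ be equal to $1$ on $K$ and to $-1$ outside a compact
subset of $O$. By Baire's theorem, some $f$ with $\norm{f-f_0}<1$ lies in all
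of the countably many sets above. The set $\{f=0\}$ is compact and cannot
contain $q+1$ distinct points of one orbit. Thus $V=\{f>0\}$ has the required
properties.
\end{proof}

\section{Fractional transports and their rounding}
\label{sec:fractional}

We first express the inequality of measures as a fractional packing, which
moreover leaves an open set unused.

\begin{prop}
\label{prop:fractional}
Let $K$ be compact and $U$ be open and nonempty, with $\mu(K)<\mu(U)$ for all
$\mu\in\Inv$. Then there are a nonempty open set $W\subset U$, a number
$0<\theta<1$, a set $A\in\cR$ containing $K$, and finitely many $A_i\in\cR$,
$s_i\in\cS$, $c_i>0$ such that $\overline{A_i}\subset\dom s_i$,
$s_i\overline{A_i}\subset U\setminus W$, and
\begin{equation}
\label{eq:fractional}
\sum_ic_i1_{A_i}=1_A,\qquad \sum_ic_i1_{s_iA_i}\le\theta.
\end{equation}
\end{prop}

\begin{proof}
For $f\in C_c(X)_+$, let $\cT(f)\subset C_c(U)_+$ be the set of all finite
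sums $\sum_i(s_i)_*h_i$, where $f=\sum_ih_i$, $h_i\in C_c(X)_+$, $s_i\in\cS$
and $\supp h_i\subset s_i^{-1}U$. It is nonempty by {\condmin} and a partition
of unity. We have
\begin{equation}
\label{eq:T}
\cT(f_1+f_2)=\cT(f_1)+\cT(f_2),\qquad \cT(cf)=c\,\cT(f),\qquad
\cT(s_*f)=\cT(f)
\end{equation}
for $c\ge0$ and $\supp f\subset\dom s$. For the inclusion $\subset$ in the
first identity, split each $h_i$ into the two continuous functions
$h_if_j/(f_1+f_2)$, taken to be zero where $f_1+f_2=0$. The remaining
inclusions are immediate.

Let $\cT$ be the union of the sets $\cT(f)$ with $f\ge1$ on $K$. It is convex.
Suppose that it does not meet the open unit ball of $C_0(U,\R)$. By the
Hahn--Banach theorem there is a signed measure $\nu$ on $U$ of norm $1$ such
that $\nu\ge1$ on $\cT$. Replacing $\nu$ by $|\nu|$, we may assume that it is
a probability measure. Put
\[
\mu(f)=\inf\{\nu(\varphi)\mid\varphi\in\cT(f)\}\qquad(f\in C_c(X)_+).
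\]
By~\eqref{eq:T}, this defines an invariant Radon measure. We have
$\mu(f)\ge1$ whenever $f\ge1$ on $K$, so $\mu(K)\ge1$ and $\mu\in\Inv$. If
$\supp f\subset U$, then $f\in\cT(f)$ and $\mu(f)\le\nu(f)$. Hence
$\mu(U)\le1$, which contradicts the hypothesis.

Thus there are $f\in C_c(X)_+$ with $f\ge1$ on $K$ and $\varphi_0\in\cT(f)$
with $\norm{\varphi_0}<1$. Choose $n$ with $(1+1/n)\norm{\varphi_0}<1$, and
apply Lemma~\ref{lem:multiplicity}(1) inside $U$. Take $\rho\in C_c(W_0)$ with
$0\le\rho\le1$ and $\rho=1$ on a nonempty open set $W$. The function
\[
\varphi=(1-\rho)\varphi_0+\frac1n\sum_{j=1}^n(t_j)_*(\rho\varphi_0)
\]
vanishes on $W$ and has norm less than $1$. It belongs to $\cT(\varphi_0)$,
which equals $\cT(f)$ by~\eqref{eq:T}. Write $\varphi=\sum_i(s_i)_*h_i$ with
$\sum_ih_i=f$.

It remains to replace the $h_i$ by step functions. For $\varepsilon>0$ and
integers $j\ge1$, Lemma~\ref{lem:basis} gives $V_{ij}\in\cR$ with
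\[
\{h_i\ge(j+1)\varepsilon\}\subset V_{ij}\subset\overline{V_{ij}}
\subset\{h_i>j\varepsilon\}.
\]
The finite sum $h_i'=\varepsilon\sum_j1_{V_{ij}}$ satisfies
$h_i-2\varepsilon\le h_i'\le h_i$. Fix $\beta$ with
$\norm{\varphi}<\beta<1$, and take $\varepsilon$ so small that
$h'=\sum_ih_i'$ is at least $\beta$ on $K$. Put $A=\{h'\ge\beta\}\in\cR$. The
functions equal to $h_i'/h'$ on $A$ and to zero elsewhere have sum $1_A$, and
their translates by the $s_i$ have sum at most $\norm{\varphi}/\beta<1$. Their
positive level sets belong to $\cR$. The closures of these level sets lie in
$\{h_i>0\}$, which $s_i$ maps into $\{\varphi>0\}\subset U\setminus W$.
Expanding each function over its level sets and reindexing
gives~\eqref{eq:fractional}.
\end{proof}

We use the Lov\'asz local lemma in the following
form~\cite[Corollary~5.1.2]{AS}. Consider finitely many events, each
determined by some members of a finite family of independent random variables.
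Suppose that each event has probability at most $p$ and shares a variable with
at most $\Delta$ events, itself included. If $ep\Delta\le1$, then with
positive probability none of the events occurs.

Rounding by the local lemma is a standard device for finite packing
problems~\cite{Sr}. Its use for continuous constructions is known to require
stronger hypotheses in general~\cite{Be}. The point of the next proposition is
that bi-Lipschitz maps lead to a finite problem whose dependency degree does
not grow as the mesh tends to zero.

\begin{prop}
\label{prop:rounding}
Let $Z\subset X$ be compact, and let $Z_1,\dots,Z_D$ be relatively clopen
subsets of $Z$. For $1\le\alpha\le D$, let $g_\alpha\in\cS$ be a
$\Lambda$-bi-Lipschitz map defined on $Z_\alpha$, where $\Lambda\ge1$, and let
$c_\alpha>0$. Suppose that
\[
\sum_\alpha c_\alpha1_{Z_\alpha}=1_Z,\qquad
\sum_\alpha c_\alpha1_{g_\alpha Z_\alpha}\le\varepsilon.
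\]
If an integer $m\ge1$ satisfies
\begin{equation}
\label{eq:lll}
e\,9^qD^2\Lambda^{2q}\,(3^q\varepsilon)^m\le1,
\end{equation}
then $Z$ has a transport into $\bigcup_\alpha g_\alpha Z_\alpha$ of
multiplicity less than $m$.
\end{prop}

\begin{proof}
By compactness we can choose $\delta>0$ so that every set $Y\subset\R^q$ of
diameter at most $\delta$ has the following two properties.
\begin{enumerate}
\item[(i)] If $Y$ meets $Z_\alpha$, then $Y\cap Z\subset Z_\alpha$.
\item[(ii)] The sets $g_\alpha Z_\alpha$ which meet $Y$ have a common point.
In particular, the sum of their weights $c_\alpha$ is at most $\varepsilon$.
\end{enumerate}
Let $Q$ range over the closed cubes of a grid of side $\delta$ which meet $Z$.
By (i), the weights $c_\alpha$ with $Q\cap Z\subset Z_\alpha$ have sum $1$.
Choose an index $\alpha(Q)$ with these probabilities, independently for the
different cubes. Then $(Q\cap Z,g_{\alpha(Q)})_Q$ is a transport of $Z$.

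Let $R$ range over the closed cubes of a second grid, of side
$\delta/\Lambda$, and put
\[
\cP(R)=\{(Q,\alpha)\mid Q\cap Z\subset Z_\alpha,\
g_\alpha(Q\cap Z)\cap R\ne\emptyset\}.
\]
This set is empty for all but finitely many $R$. For fixed $\alpha$, the set
$g_\alpha^{-1}R$ has diameter at most $\delta$, so it meets at most $3^q$
cubes $Q$. Together with (ii), this gives
\[
|\cP(R)|\le3^qD,\qquad
\sum_{(Q,\alpha)\in\cP(R)}c_\alpha\le3^q\varepsilon.
\]
Let $\mathcal E_R$ be the event that $(Q,\alpha(Q))\in\cP(R)$ for at least $m$
cubes $Q$. By independence and a union bound over sets of $m$ cubes, its
probability is at most $(3^q\varepsilon)^m$. It is determined by the at most
$3^qD$ variables $\alpha(Q)$ for which $Q$ occurs in $\cP(R)$.

Conversely, if $Q\cap Z\subset Z_\alpha$, then $g_\alpha(Q\cap Z)$ has
diameter at most $\Lambda\delta$. It therefore meets at most
$(\Lambda^2+2)^q\le3^q\Lambda^{2q}$ cubes $R$. Thus each variable occurs in at
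most $3^qD\Lambda^{2q}$ events, and we may take $\Delta=9^qD^2\Lambda^{2q}$.
By~\eqref{eq:lll} and the local lemma, there is a choice for which no
$\mathcal E_R$ occurs. The corresponding transport has multiplicity less than
$m$.
\end{proof}

\section{Augmenting walks and comparison}
\label{sec:comparison}

Fix data $(A_i,s_i,c_i)_{i=1}^n$, $A$ and $\theta$ as in
Proposition~\ref{prop:fractional}. Let $\sigma_i$ be the restriction of $s_i$
to $A_i$, and put $B=\bigcup_i\sigma_iA_i$. Images and inverse images under
the partial bijections $\sigma_i$ preserve $\cR$. We form the bipartite graph
on the disjoint union of $A$ and $B$ in which $a\in A_i$ is adjacent to
$\sigma_ia$.

By a \emph{matching} we mean a family of pairwise disjoint sets
$M_i\subset A_i$ in $\cR$ such that the sets $\sigma_iM_i$ are pairwise
disjoint. For $a\in M_i$, the vertices $a$ and $\sigma_ia$ are called
\emph{partners}. An \emph{alternating walk} of length $k\ge0$ is a sequence
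\[
a_0,b_0,a_1,b_1,\dots,a_k,b_k
\]
in which $a_0\in A$ has no partner, $b_l\in B$ is adjacent to $a_l$, and
$a_{l+1}$ is the partner of $b_l$. It is \emph{augmenting} if $b_k$ has no
partner.

The following lemma is the phase argument of J.~Hopcroft and
R.~Karp~\cite{HK}. For measurable versions see~\cite{EL,LN}, and for a clopen
version see~\cite{LMW}. We give the proof to make clear that it stays within
$\cR$ and needs no freeness.

\begin{lem}
\label{lem:matching}
For every $k\ge0$ there is a matching with no augmenting walk of length less
than $k$.
\end{lem}

\begin{proof}
For $k=0$ take the empty matching. Suppose that a matching $M$ works for $k$.
For a vertex $v$, let $d(v)$ be the least $l$ such that $v$ occurs as $a_l$ or
$b_l$ in an alternating walk, with $d(v)=\infty$ if there is no such $l$. Then
$d(a)=0$ if $a\in A$ has no partner, and $d(b)\ge k$ if $b\in B$ has no
partner. Moreover $d(b)\le d(a)$ if $a\in A$ and $b\in B$ are adjacent, and
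$d(a)=d(b)+1$ if they are partners. Consequently, every augmenting walk of
length $k$ satisfies
\begin{equation}
\label{eq:layers}
d(a_l)=d(b_l)=l\qquad(0\le l\le k).
\end{equation}
In particular, its vertices are distinct.

Say that such a walk has \emph{type} $(i_0,j_0,\dots,i_{k-1},j_{k-1},i_k)$ if
$b_l=\sigma_{i_l}a_l$ for $l\le k$ and $a_{l+1}\in M_{j_l}$ for $l<k$. For a
fixed type, the starting points of these walks form a set in $\cR$, and each
vertex is obtained from $a_0$ by a fixed composition of the maps
$\sigma_i^{\pm1}$. By injectivity and~\eqref{eq:layers}, distinct walks of the
same type have no vertex in common.

Go through the finitely many types in turn. At each stage select all the
augmenting walks of that type which are disjoint from the walks selected
earlier. This gives a maximal disjoint family of augmenting walks of length
$k$, and at each stage the selected starting points form a set in $\cR$. On
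every selected walk, discard the old pairs and make $a_l$ the partner of $b_l$
for $0\le l\le k$. The result is a matching $M'$. Every vertex with a partner
in $M$ has one in $M'$, and the selected vertices are paired among themselves.

Keep the function $d$ defined by $M$. If $a\in A$ and $b\in B$ are partners in
$M'$, then $d(a)=d(b)$ when they are selected, and $d(a)=d(b)+1$ otherwise.
Consider an augmenting walk for $M'$ of length at most $k$. It starts where
$d=0$ and ends where $d\ge k$. Hence it has length exactly $k$ and uses no
selected pair of partners. Its endpoints are not selected either, since they
have no partners in $M'$. It is therefore an augmenting walk for $M$ disjoint
from all the selected walks, contrary to maximality. Thus $M'$ works for
$k+1$.
\end{proof}

The next lemma gives a pointwise counterpart of the exponential decay of the
unmatched set in~\cite{LN}. Let $L\ge1$ be a common bi-Lipschitz constant for
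$s_1,\dots,s_n$.

\begin{lem}
\label{lem:remainder}
Let $(M_i)_i$ be a matching with no augmenting walk of length less than $k$,
and put $Z=A\setminus\bigcup_iM_i$. There are sets $Z_w\in\cR$, weights
$c_w>0$ and $L^{2k}$-bi-Lipschitz maps $g_w\in\cS$, indexed by a set of
cardinality $n^{2k}$, such that $\overline{Z_w}\subset\dom g_w$,
$g_wZ_w\subset A$, and
\[
\sum_wc_w1_{Z_w}=1_Z,\qquad \sum_wc_w1_{g_wZ_w}\le\theta^k.
\]
\end{lem}

\begin{proof}
Let $\tau_{ij}=(\sigma_j|_{M_j})^{-1}\sigma_i$, a partial bijection of $A$.
For a word $w=((i_1,j_1),\dots,(i_l,j_l))$, let $Z_w$ be the set of points of
$Z$ at which $\tau_{i_lj_l}\cdots\tau_{i_1j_1}$ is defined, and put
\[
g_w=s_{j_l}^{-1}s_{i_l}\cdots s_{j_1}^{-1}s_{i_1},\qquad
c_w=c_{i_1}\cdots c_{i_l}.
\]
Then $Z_w\in\cR$ and $g_wZ_w\subset A$. Since each $\overline{A_i}$ is a
compact subset of $\dom s_i$, we also have $\overline{Z_w}\subset\dom g_w$. We
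prove the two formulas for words of length $l\le k$, with $\theta^l$ in place
of $\theta^k$, by induction on $l$. They hold for the empty word.

Let $l<k$, $|w|=l$, $z\in Z_w$ and $a=g_wz$. If $a\in A_i$, then $\sigma_ia$
ends an alternating walk of length $l$, so it has a partner. Hence $\tau_{ij}$
is defined at $a$ for exactly one $j$. Since $\sum_ic_i1_{A_i}(a)=1$, the
first formula passes from $l$ to $l+1$.

Put $\psi_l=\sum_{|w|=l}c_w1_{g_wZ_w}$. The function $\psi_{l+1}$ vanishes off
$\bigcup_jM_j$. If $a'\in\bigcup_jM_j$ has partner $b$, then
\[
\psi_{l+1}(a')=\sum_{i\colon b\in\sigma_iA_i}c_i\,\psi_l(\sigma_i^{-1}b)
\le\theta^{l+1}
\]
by~\eqref{eq:fractional}. This is the second formula.
\end{proof}

\begin{thm}
\label{thm:comparison}
Every pseudogroup satisfying {\condlip} and {\condmin} has comparison. In
particular, this holds for the holonomy of any minimal $C^1$ foliation, for
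any minimal $C^1$ action of a countable group on a manifold, and for any
minimal bi-Lipschitz action of a countable group on a compact doubling metric
space.
\end{thm}

\begin{proof}
By Remark~\ref{rmk:isolated} we may assume that $X$ has no isolated points.
Let $K$ and $U$ be as in the definition of comparison, with $K\ne\emptyset$.
Take the data of Proposition~\ref{prop:fractional}, with $n$ and $L$ as above,
and choose disjoint nonempty open sets $W_1,W_2\subset W$. The order of the
following three choices is essential.

First, choose $m\ge1$ such that
\[
\kappa=\theta^mn^4L^{4q}<1.
\]

Second, take $W_0$ from Lemma~\ref{lem:multiplicity}(2) for $W_1$ and $m$. By
{\condmin}, Lemma~\ref{lem:basis} and the compactness of $\overline A$, there
are a partition of $A$ into sets $P_1,\dots,P_r\in\cR$ and maps
$v_1,\dots,v_r\in\cS$ with $\overline{P_l}\subset v_l^{-1}W_0$. Let $L_0\ge1$
be a common bi-Lipschitz constant for the $v_l$.

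Third, choose $k$ so large that
\begin{equation}
\label{eq:choice}
e\,9^qr^2L_0^{2q}(3^qr)^m\,\kappa^k\le1.
\end{equation}

Apply Lemmas~\ref{lem:matching} and~\ref{lem:remainder} with this $k$. For
$\alpha=(w,l)$ with $1\le l\le r$, put
\[
Z_\alpha=Z_w\cap g_w^{-1}P_l\in\cR,\qquad g_\alpha=v_lg_w,\qquad
c_\alpha=c_w.
\]
There are $D=rn^{2k}$ indices $\alpha$, and each $g_\alpha$ is
$\Lambda$-bi-Lipschitz with $\Lambda=L_0L^{2k}$. Moreover
$g_\alpha Z_\alpha\subset W_0$ and
\begin{equation}
\label{eq:final-load}
\sum_\alpha c_\alpha1_{Z_\alpha}=1_Z,\qquad
\sum_\alpha c_\alpha1_{g_\alpha Z_\alpha}\le r\theta^k.
\end{equation}

The union of the boundaries of all the $M_i$ and all the $Z_\alpha$ is thin.
By Lemma~\ref{lem:thin}, it has an open neighborhood $V$ with
\[
V\prec W_2.
\]
The sets $M_i\setminus V$ are compact, and their images under the $s_i$ are
disjoint. Hence
\[
\bigcup_i(M_i\setminus V)\prec U\setminus W.
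\]
Finally, $Z\setminus V$ is compact, and the sets $Z_\alpha\setminus V$ are
relatively clopen in it. By~\eqref{eq:final-load}, they satisfy the hypotheses
of Proposition~\ref{prop:rounding} with $\varepsilon=r\theta^k$, and
condition~\eqref{eq:lll} is exactly~\eqref{eq:choice}. Therefore
$Z\setminus V$ has a transport into $W_0$ of multiplicity less than $m$. By
the choice of $W_0$,
\[
Z\setminus V\prec W_1.
\]
The left hand sides of these three relations cover $A\supset K$, and the right
hand sides are disjoint subsets of $U$. Thus $K\prec U$.
\end{proof}

As a first consequence, Tarski's alternative holds with Borel pieces.

\begin{cor}
Let a countable group act minimally by $C^1$ diffeomorphisms on a closed
manifold $X$. If there is no invariant probability measure, then any two Borel
sets with nonempty interior are equidecomposable with finitely many Borel
pieces.
\end{cor}

\begin{proof}
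By Theorem~\ref{thm:comparison}, $X\prec U$ for every nonempty open set $U$.
So each of the two sets injects into the other by a map which is given by
group elements on finitely many Borel pieces. The Schr\"oder--Bernstein
construction yields a bijection of the same kind.
\end{proof}

\section{Pure infiniteness and transverse measures}
\label{sec:dichotomy}

The passage from comparison to pure infiniteness is due to X.~Ma~\cite{Ma} for
Hausdorff groupoids; see~\cite{GGKN} for a short proof for group actions,
and~\cite{KM,KMP} for the non-Hausdorff theory. We include the argument in the
form that we need.

For positive elements of a C$^*$-algebra, write $a\precsim b$ if $a$ is a
limit of elements of the form $x^*bx$. This relation is transitive, and
$\norm{a-b}<\varepsilon$ implies $(a-\varepsilon)_+\precsim b$. An infinite
dimensional C$^*$-algebra is simple and purely infinite exactly when
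$a\precsim b$ for all positive $a$ and all nonzero positive $b$; see~\cite{KR}
for these facts. A simple C$^*$-algebra is stably finite if its stabilization
contains no infinite projection.

\begin{prop}
\label{prop:cuntz}
Let $f,h\in C_0(X)_+$ with $h\ne0$. If $\mu(\{f>0\})<\mu(\{h>0\})$ for all
$\mu\in\Inv$, then $f\precsim h$ in $C^*_r(G)$.
\end{prop}

\begin{proof}
Put $f_\varepsilon=(f-\varepsilon)_+$ for $\varepsilon>0$. By
Theorem~\ref{thm:comparison}, $\supp f_\varepsilon$ has a finite open cover
$(V_i)_i$ such that the sets $s_iV_i$ are disjoint subsets of $\{h>0\}$, for
suitable $s_i\in\cS$. Take $\rho_i\in C_c(V_i)_+$ with $\sum_i\rho_i=1$ on
$\supp f_\varepsilon$, and put
$v=\sum_iu_{s_i}(\rho_if_\varepsilon)^{1/2}$. Disjointness gives
$v^*v=f_\varepsilon$. Choose $g\in C_c(X)_+$ with $g^2h=1$ on
$\bigcup_is_i(\supp\rho_i)$. Then $f_\varepsilon=(gv)^*h(gv)$, and we let
$\varepsilon$ tend to $0$.
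\end{proof}

Let $X_0$ be the set of points $x$ such that every $s\in\cS$ fixing $x$ is the
identity near $x$. For a foliation, these are the points on leaves without
holonomy. The set $X_0$ is invariant. It is dense by Baire's theorem, since
the boundary in $\dom s$ of the fixed point set of $s$ is nowhere dense. For
$x\in X_0$, the set $G_x$ is identified with the orbit of $x$. Taking one
$\lambda_x$ for each orbit in $X_0$, we obtain a representation $\pi$ of
$C^*_r(G)$ on $\ell^2(X_0)$ with
\[
\pi(u_sf)\delta_x=f(x)\delta_{sx}.
\]
It is faithful on $C_0(X)$. We denote its image by $\Cess(G)$; this is the
essential C$^*$-algebra of $G$~\cite{KM}.

\begin{lem}
\label{lem:diagonal}
For every nonzero positive $a\in\Cess(G)$ there is a nonzero $h\in C_c(X)_+$
with $h\precsim a$.
\end{lem}

\begin{proof}
After rescaling, $\langle a\delta_x,\delta_x\rangle=1$ for some $x\in X_0$.
Choose a finite sum $b=\sum_i\pi(u_{s_i}f_i)$ with $\norm{a-b}<1/4$. Let $I$
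be the set of indices for which $s_i$ is defined at $x$ and fixes it, and put
$\varphi=\sum_{i\in I}f_i$. Then
$\varphi(x)=\langle b\delta_x,\delta_x\rangle$.

Choose an open neighborhood $V$ of $x$ on which $|\varphi-1|<1/4$, on which
$s_i$ is the identity for $i\in I$, and such that
$V\cap s_i(V\cap\supp f_i)=\emptyset$ for $i\notin I$. Let $g\in C_c(V)$
satisfy $0\le g\le1$ and $g(x)=1$. Then $gbg=\varphi g^2$, and so
$\norm{gag-g^2}<1/2$. Hence $h=(g^2-1/2)_+$ satisfies
$h\precsim gag\precsim a$.
\end{proof}

\begin{thm}
\label{thm:dichotomy}
Let $G$ be the groupoid of germs of a pseudogroup satisfying {\condlip} and
{\condmin}.
\begin{enumerate}
\item If $\Inv=\emptyset$, then $\Cess(G)$ is simple and purely infinite.
\item Suppose that $C^*_r(G)$ is simple, which is always the case when $G$ is
Hausdorff. Then $C^*_r(G)$ is purely infinite if $\Inv=\emptyset$, and stably
finite otherwise.
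\end{enumerate}
\end{thm}

\begin{proof}
(1) The space $X$ is infinite by Remark~\ref{rmk:isolated}, so the algebra is
infinite dimensional. Let $a\ne0$ and $b$ be positive elements. By
Proposition~\ref{prop:cuntz} and Lemma~\ref{lem:diagonal}, every
$f\in C_c(X)_+$ satisfies $f\precsim a$, and hence $fbf\precsim a$. Letting
$f$ run through an approximate unit gives $b\precsim a$.

(2) By Lemma~\ref{lem:diagonal}, a nonzero closed ideal of $\Cess(G)$ contains
a nonzero element of $C_c(X)_+$. By {\condmin} it then contains $C_c(X)$, so
$\Cess(G)$ is always simple. If $G$ is Hausdorff, restriction to $X$ is a
faithful conditional expectation from $C^*_r(G)$ onto $C_0(X)$. Since $X_0$ is
dense, $\pi$ is then faithful, and $C^*_r(G)$ is simple.

Now suppose only that $C^*_r(G)$ is simple. Then $\pi$ is faithful, and the
case $\Inv=\emptyset$ follows from (1). If $\mu\in\Inv$, put
\[
\tau(a)=\int_X\langle\lambda_x(a)\delta_x,\delta_x\rangle\,d\mu(x)
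\qquad(a\ge0).
\]
This weight extends $\mu$, and it is lower semicontinuous by Fatou's lemma.
For any $a\in C^*_r(G)$ and $\gamma\in G_x$, write
$a(\gamma)=\langle\lambda_x(a)\delta_x,\delta_\gamma\rangle$. Then
$a^*(\gamma)=\overline{a(\gamma^{-1})}$ and
\[
\tau(a^*a)=\int_X\sum_{\gamma\in G_x}|a(\gamma)|^2\,d\mu(x).
\]
Since $\mu$ is invariant, the measure on $G$ which appears here is preserved
by inversion. Thus $\tau$ is a trace. It is finite and nonzero on $C_c(X)_+$,
so by simplicity it is faithful and densely defined. Its extension to the
stabilization is therefore finite and strictly positive on every nonzero
projection. Hence no projection is infinite.
\end{proof}

\begin{cor}
\label{cor:foliation}
Let $F$ be a $C^1$ foliation of any codimension such that $C^*_r(M;F)$ is
simple, for instance a minimal foliation with Hausdorff holonomy groupoid.
Then $C^*_r(M;F)$ is stably finite if $F$ has a nonzero holonomy invariant
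transverse Radon measure, and purely infinite otherwise.

Likewise, let a countable group $\Gamma$ act minimally and topologically
freely by $C^1$ diffeomorphisms on a closed manifold $X$. Then
$C(X)\rtimes_r\Gamma$ is stably finite if there is an invariant probability
measure, and purely infinite otherwise.
\end{cor}

\begin{proof}
If the orbit of $x$ misses a nonempty open set $O$, then $\lambda_x$ vanishes
on $C_0(O)$. So simplicity implies {\condmin}, and
Theorem~\ref{thm:dichotomy} applies. For a topologically free action, the
groupoid of germs is the transformation groupoid, which is Hausdorff.
\end{proof}

\begin{rmk}
Let $F$ be a smooth oriented foliation of dimension $p\ge1$ on a closed
manifold. D.~Sullivan~\cite{Su} proved that $F$ has no nonzero invariant
transverse measure if and only if some exact $p$-form is positive on the
leaves. Hence a simple $C^*_r(M;F)$ is purely infinite exactly when such a
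form exists.
\end{rmk}

\subsection{Sharpness of the Lipschitz condition}
\label{sec:sharp}

We finish by showing that, in Theorem~\ref{thm:comparison}, the Lipschitz
condition cannot be replaced by a H\"older condition, and the doubling
condition cannot be omitted. We use the result of Boldrini and
Prasad~\cite{BP} that the free group $F_\infty$ has a minimal topologically
free action on the Cantor set without comparison.

\begin{prop}
\label{prop:sharp}
There is a minimal topologically free action of $F_\infty$ without comparison
on a Cantor subset of $\R$, in which every group element acts by a H\"older
map. The same action is bi-Lipschitz for another compatible metric.
\end{prop}

\begin{proof}
Start with the action of~\cite{BP} on a Cantor set $X$. Give the $i$-th free
generator length $i$, and let $\ell$ be the resulting word length. There are
at most $3^n$ elements with $\ell(g)\le n$. Enumerate the clopen subsets of
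$X$ as $O_1,O_2,\dots$, and let $\cP_n$ be the partition generated by the sets
$gO_j$ with $\ell(g)\le n$ and $j\le n$. Then $\cP_0=\{X\}$ and
$|\cP_n|\le2^{n3^n}$. For $x\ne y$, let $n(x,y)$ be the largest $n$ such that
$x$ and $y$ lie in the same atom of $\cP_n$. By construction,
\begin{equation}
\label{eq:depth}
n(gx,gy)\ge n(x,y)-\ell(g).
\end{equation}
Thus the action is bi-Lipschitz for the ultrametric $2^{-n(x,y)}$.

Put $r_n=2^{-10^n}$ for all integers $n$. For $n\ge1$ we have
$2|\cP_n|r_n\le r_{n-1}$. We can therefore assign inductively to each atom of
$\cP_n$ a closed interval of length $r_n$, contained in the interval of its
parent, so that distinct intervals of level $n$ are at distance at least
$r_n$. This embeds $X$ in $\R$, with
\[
r_{n(x,y)+1}\le|x-y|\le r_{n(x,y)}.
\]
Writing $\beta=10^{-\ell(g)-1}$ and using~\eqref{eq:depth}, we obtain
\[
|gx-gy|\le r_{n(x,y)-\ell(g)}=r_{n(x,y)+1}^{\,\beta}\le|x-y|^\beta.
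\qedhere
\]
\end{proof}

\begin{thebibliography}{GGKN}

\bibitem[AS]{AS} N.~Alon and J.~H. Spencer, \emph{The probabilistic method},
4th ed., Wiley, 2016.

\bibitem[AD]{AD} C.~Anantharaman-Delaroche, \emph{Purely infinite
C$^*$-algebras arising from dynamical systems}, Bull. Soc. Math. France
\textbf{125} (1997), 199--225.

\bibitem[As]{As} P.~Assouad, \emph{Plongements lipschitziens dans $\R^n$},
Bull. Soc. Math. France \textbf{111} (1983), 429--448.

\bibitem[Be]{Be} A.~Bernshteyn, \emph{Probabilistic constructions in
continuous combinatorics and a bridge to distributed algorithms}, Adv. Math.
\textbf{415} (2023).

\bibitem[BP]{BP} P.~Boldrini and A.~Prasad, \emph{Topologically free minimal
actions without dynamical comparison}, arXiv:2607.01896.

\bibitem[BL]{BL} C.~B\"onicke and K.~Li, \emph{Ideal structure and pure
infiniteness of ample groupoid C$^*$-algebras}, Ergodic Theory Dynam. Systems
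\textbf{40} (2020), 34--63.

\bibitem[Co]{Co} A.~Connes, \emph{A survey of foliations and operator
algebras}, Proc. Sympos. Pure Math. \textbf{38}, Part 1, Amer. Math. Soc.,
1982, 521--628.

\bibitem[DZ]{DZ} T.~Downarowicz and G.~Zhang, \emph{Symbolic extensions of
amenable group actions and the comparison property}, Mem. Amer. Math. Soc.
\textbf{281} (2023).

\bibitem[EL]{EL} G.~Elek and G.~Lippner, \emph{Borel oracles. An analytical
approach to constant-time algorithms}, Proc. Amer. Math. Soc. \textbf{138}
(2010), 2939--2947.

\bibitem[ET]{ET} G.~Elek and \'A.~Tim\'ar, \emph{The almost finite--purely
infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem[FS]{FS} T.~Fack and G.~Skandalis, \emph{Sur les repr\'esentations et
id\'eaux de la C$^*$-alg\`ebre d'un feuilletage}, J. Operator Theory
\textbf{8} (1982), 95--129.

\bibitem[GGKN]{GGKN} E.~Gardella, S.~Geffen, J.~Kranz, and P.~Naryshkin,
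\emph{Classifiability of crossed products by nonamenable groups}, J. Reine
Angew. Math. \textbf{797} (2023), 285--312.

\bibitem[GHK]{GHK} S.~Geffen, S.~Hua, and J.~Kranz, \emph{Dynamical comparison
for local homeomorphisms}, arXiv:2608.13000.

\bibitem[GL]{GL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness
for actions of amenable groups}, arXiv:2609.23702.

\bibitem[HS]{HS} M.~Hilsum and G.~Skandalis, \emph{Stabilit\'e des
C$^*$-alg\`ebres de feuilletages}, Ann. Inst. Fourier \textbf{33} (1983),
201--208.

\bibitem[HK]{HK} J.~E. Hopcroft and R.~M. Karp, \emph{An $n^{5/2}$ algorithm
for maximum matchings in bipartite graphs}, SIAM J. Comput. \textbf{2} (1973),
225--231.

\bibitem[Ke]{Ke} D.~Kerr, \emph{Dimension, comparison, and almost finiteness},
J. Eur. Math. Soc. \textbf{22} (2020), 3697--3745.

\bibitem[KR]{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Non-simple purely
infinite C$^*$-algebras}, Amer. J. Math. \textbf{122} (2000), 637--666.

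\bibitem[KM]{KM} B.~K. Kwa\'sniewski and R.~Meyer, \emph{Essential crossed
products for inverse semigroup actions: simplicity and pure infiniteness},
Doc. Math. \textbf{26} (2021), 271--335.

\bibitem[KMP]{KMP} B.~K. Kwa\'sniewski, R.~Meyer, and A.~Prasad, \emph{Type
semigroups for twisted groupoids and a dichotomy for groupoid C$^*$-algebras},
arXiv:2502.17190.

\bibitem[LS]{LS} M.~Laca and J.~Spielberg, \emph{Purely infinite
C$^*$-algebras from boundary actions of discrete groups}, J. Reine Angew.
Math. \textbf{480} (1996), 125--139.

\bibitem[Li]{Li} E.~Lindenstrauss, \emph{Lowering topological entropy},
J. Anal. Math. \textbf{67} (1995), 231--267.

\bibitem[LMW]{LMW} C.~Liu, X.~Ma, and J.~Wu, \emph{Groupoid strict comparison
for ample groupoids: fiberwise supramenability and topological amenability},
arXiv:2610.08511.

\bibitem[LN]{LN} R.~Lyons and F.~Nazarov, \emph{Perfect matchings as IID
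factors on non-amenable groups}, European J. Combin. \textbf{32} (2011),
1115--1125.

\bibitem[Ma]{Ma} X.~Ma, \emph{Purely infinite locally compact Hausdorff
\'etale groupoids and their C$^*$-algebras}, Int. Math. Res. Not. (2022),
8420--8471.

\bibitem[Na]{Na} P.~Naryshkin, \emph{Polynomial growth, comparison, and the
small boundary property}, Adv. Math. \textbf{406} (2022).

\bibitem[RS]{RS} T.~Rainone and A.~Sims, \emph{A dichotomy for groupoid
C$^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 521--563.

\bibitem[R{\o}]{Ro} M.~R{\o}rdam, \emph{A simple C$^*$-algebra with a finite
and an infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

\bibitem[R{\o}S]{RoS} M.~R{\o}rdam and A.~Sierakowski, \emph{Purely infinite
C$^*$-algebras arising from crossed products}, Ergodic Theory Dynam. Systems
\textbf{32} (2012), 273--293.

\bibitem[Sr]{Sr} A.~Srinivasan, \emph{An extension of the Lov\'asz local
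lemma, and its applications to integer programming}, SIAM J. Comput.
\textbf{36} (2006), 609--634.

\bibitem[Su]{Su} D.~Sullivan, \emph{Cycles for the dynamical study of foliated
manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\end{thebibliography}

\end{document}
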